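# Commuting actions with a spectral gap are homogeneous

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_1\times G_2$ act smoothly on a closed manifold $M$, preserving a volume, and assume that each factor has a spectral gap on $M\times M$. We show that the action is measurably isomorphic to an affine action on a double-coset space $\Lambda\backslash H/N$. The groups $G_1$ and $G_2$ are arbitrary, and no hyperbolicity, dimension bound or invariant geometric structure is assumed. This gives the measurable form of the classification conjecture of the Zimmer program for irreducible actions of products of Kazhdan simple Lie groups and, under a spectral gap, for products such as $\mathrm{SL}(2,\mathbb R)\times\mathrm{SL}(2,\mathbb R)$. Ergodic compact principal bundles over these actions are also homogeneous, and the simple factors of their structure groups are bounded in terms of $\dim M$.

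**Keywords:** ergodic action, spectral gap, product group, principal bundle, Zimmer program

## 1. Introduction

Cocycle superrigidity [Z] says that the derivative of a volume-preserving action of a higher-rank group looks, measurably, like the derivative of an algebraic action. The main conjecture of the subject is that the action itself is algebraic, away from a small invariant set. The examples of Katok and Lewis [KL] show that such a set must be allowed.

**Definition 1.1.** Let $H$ be a Lie group with finitely many components, $\Lambda$ a lattice in $H$, and $N$ a compact subgroup.

- A transformation of $\Lambda\backslash H/N$ is *affine* if it is induced by $h\mapsto bA(h)$, where $A\in\operatorname{Aut}H$, $A(N)=N$ and $bA(\Lambda)b^{-1}=\Lambda$.
- An action of a connected Lie group on $\Lambda\backslash H/N$ is *standard* if it is by right translations, through a homomorphism from a cover of the group to the centralizer of $N$ in $H$.

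The conjecture was recently established for analytic actions of lattices.

**Theorem 1.2** (Rodriguez Hertz–Wang [RW]). *Suppose*

- *$\Gamma$ is a lattice in a connected, semisimple, linear Lie group whose noncompact simple factors all have real rank at least two, and*
- *$\Gamma$ acts real-analytically on a closed manifold, preserving an ergodic smooth volume.*

*Then, on an invariant open set of full volume, the action is analytically conjugate to an affine action on finitely many copies of a double-coset space.*

For $C^\infty$ actions of the Lie groups, see [DSVX], where partial hyperbolicity and accessibility are assumed. Both works need higher rank in every factor. Witte and Zimmer [WZ] state the conjecture for *irreducible* actions, in which each simple factor is ergodic, and they allow factors of rank one. Furman and Monod [FM] considered products of arbitrary groups. They proved cocycle superrigidity in that setting and deduced dimension bounds, but did not identify the actions.

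We show that, for a product, the homogeneous structure can be built from spectral information alone.

**Definition 1.3.** A probability-preserving action of a group on $X$ has a *stable spectral gap* if some finite subset of the group has no almost invariant vectors in $L^2_0(X\times X)$.

For a countable Kazhdan group, this is the same as weak mixing. For a noncompact simple Lie group with finite center, it follows from the usual spectral gap (see Cor. 4.6).

**Theorem 1.4.** *Suppose*

- *$G=G_1\times G_2$ is a product of two groups,*
- *$G$ acts by $C^\infty$ diffeomorphisms on a closed manifold $M$, preserving a smooth probability volume $\mu$, and*
- *each of $G_1$ and $G_2$ has a stable spectral gap on $M$.*

*Then the action is measurably isomorphic to an affine action on some $\Lambda\backslash H/N$, with its Haar measure.*

The factors may be free groups. For example, the hypotheses hold for two nonamenable subgroups of $\mathrm{SL}(2,\mathbb Z)$ acting by left and right multiplication on the $2\times2$ matrices over $\mathbb R/\mathbb Z$. In general there is no Lie group or lattice in the hypotheses, so both must be constructed from the dynamics.

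**Corollary 1.5.** *Suppose*

- *$G$ is a connected, semisimple Lie group with finite center and no compact factors,*
- *$G$ acts smoothly on a closed manifold $M$, preserving a volume, and*
- *at least two simple factors of $G$ have a spectral gap on $M$.*

*Then the action is measurably isomorphic to a standard action.*

An ergodic Kazhdan factor has a spectral gap. So every irreducible volume-preserving action of, say, $\mathrm{Sp}(n,1)\times\mathrm{Sp}(m,1)$ on a closed manifold, with $n,m\ge2$, is measurably standard.

Witte and Zimmer proved that an ergodic compact principal bundle is standard if its base is standard and it has an invariant connection. They asked whether a single base can carry ergodic bundles with every compact connected structure group. For the actions above, we need neither of their two assumptions, and the answer is no.

**Corollary 1.6.** *In the setting of Cor. 1.5, let $K$ be a compact, connected Lie group, and let $P\to M$ be a smooth principal $K$-bundle to which the action lifts smoothly and ergodically. Then*

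1. *$P$ is measurably isomorphic to a standard $G$-space, and*
2. *every simple factor of $K$ has dimension at most $d(d+1)/2$, where $d=\dim M$.*

**Remark 1.7.** Our isomorphisms are measurable. We do not prove that they are smooth on an open set, and we do not remove the spectral gap for factors without property (T).

Section 2 shows that the derivative is constant modulo a compact group. Section 3 shows that the resulting measurable structure is smooth off sets of small measure. In Section 4 this structure yields a Lie algebra, which we integrate. The main tool is a grid in $G$, formed from a random walk in each factor. Most of its rows and columns avoid any given small set, and every row meets every column.

Section 2 extends ideas of [FM]. Playing the spectral gap of one factor against the other goes back to Popa [P]; see also [GIT]. A coframe with constant structure functions is also the route to the homogeneous model in [RW]. Assembling a group from relations inside stable subgroups follows an idea of Damjanović and Katok [DK]. The regularity argument is of Campanato type. For a different regularity theorem, on invariant metrics of Kazhdan groups, see [LM].

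## 2. The measurable category

**Notation 2.1.** We keep the hypotheses of Thm. 1.4.

- $S_i\subset G_i$ is a finite symmetric set as in Defn. 1.3, $\Gamma_i=\langle S_i\rangle$, and $\Gamma=\Gamma_1\times\Gamma_2$.
- $\nu_i$ is the average of $\delta_1$ and the uniform measure on $S_i$, and $\nu=\nu_1*\nu_2$.
- $Q_i$ and $Q$ are the corresponding averaging operators. They are positive.
- $X$ is $M$ or a power of $M$. The letters $C,c$ denote positive constants.

For unitary representations, $\|(\pi\otimes\tau)(\nu_i)\|^2\le\|(\pi\otimes\bar\pi)(\nu_i)\|$. So there is $\rho<1$ that bounds $Q_i$ on every $L^2_0(X)$. We use two consequences repeatedly.

**(2.2)** If $\mu(\Omega)>\theta$, let $n(x)$ be least such that $Q^m1_\Omega(x)>\theta$ for all $m\ge n(x)$. By Chebyshev's inequality, $\mu\{n>m\}\le Ce^{-cm}$.

**(2.3)** Each $\Gamma_i$ is weakly mixing on $X$. Hence a $\Gamma_i$-equivariant measurable map from $X$ to a real variety with an algebraic action, or to a finite cover of an orbit in such a variety, is constant. Indeed, the stabilizer of the image measure acts on its support through a compact group (cf. [Z, §3.2]).

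Let $(a_i)_{i\in\mathbb Z}$ and $(b_j)_{j\in\mathbb Z}$ be independent two-sided random walks, with $a_0=b_0=1$ and steps $\nu_1$ and $\nu_2$. For $p=(i,j)$, put $\gamma_p=a_ib_j$.

**Lemma 2.4.** *Let $B_t\subset X$, for $t\in\mathbb N$, satisfy $t^2\mu(B_t)\to0$. Call a row or column of $[-t^2,t^2]^2$* good *for $x$ if $\gamma_px\notin B_t$ for all its points $p$. Then the following holds for almost every pair of walks.*

*For each $\eta>0$, all large $t$, and $t\le n\le t^2$, there is a set of measure at most $e^{-c\eta n}$ outside which all but $\eta n$ of the rows and columns with index in $[-n,n]$ are good.*

**Proof.** Fix $(a_i)$. Row $j$ is bad when $b_jx$ lies in $B'=\bigcup_{|i|\le t^2}a_i^{-1}B_t$, and $\mu(B')\to0$ uniformly. The process $b_jx$ is a stationary Markov chain with operator $Q_2\le\Pi+\rho(1-\Pi)$, where $\Pi$ is the projection to the constants.

Let $D$ multiply by $\rho^{-1/2}$ on $B'$ and by $1$ elsewhere. Then $\|DQ_2D\|\le1+o(1)$. So the number $k$ of bad rows satisfies $\mathbb E\rho^{-k}\le\rho^{-1}(1+o(1))^{2n}$. Columns are treated in the same way. Now apply Markov's inequality and the Borel–Cantelli Lemma. ∎

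**Definition 2.5.** A *bundle* is a measurable real vector bundle of finite rank over $X$, with an action of $\Gamma$ and a measurable norm for which each element of $\Gamma$ is bounded. A section is

- *tame* if it is in $L^p$ for some $p>0$, and
- *finite* if its $\Gamma$-orbit spans a finite-dimensional space.

We write $\mathcal T(E)$ and $E^f$ for the spaces of tame and finite sections of $E$.

By (2.3), evaluation at almost every point is injective on any finite-dimensional $\Gamma_i$-invariant space of sections. So the $\Gamma_i$-finite sections form a finite-dimensional space, and the other factor preserves it. Thus **a section that is finite for $\Gamma_1$ or for $\Gamma_2$ is finite**. If $G$ acts on $E$, then it preserves $E^f$.

If $su-u$ is tame for every generator $s$, then $u$ is tame. To see this, apply (2.2) to a set where $u$ is bounded. Outside measure $Ce^{-cn}$, some path of length $n$ reaches that set with all increments at most $e^n$, so $|u|\le e^{Cn}$. The same argument shows that finite sections are tame, and that tameness does not depend on the choice of norm.

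**Lemma 2.6.** *Let $E$ be a bundle of rank $D$. There are a real algebraic group $N\subset\mathrm{GL}_D(\mathbb R)$ and a measurable $N$-subbundle $Y$ of the frames of $E$, such that a tensor on $E$ is finite if and only if it is constant in the frames of $Y$.*

*Moreover, if $g\in G$ acts on $E$, then $gY=Yl$ for some $l$ that normalizes $N$.*

**Proof.** Let $\mathcal E$ be the space of finite tensors of order at most $r$, and let $B$ be the Zariski closure of $\Gamma$ in $\mathrm{GL}(\mathcal E)$. Reading tensors in a frame maps the frame bundle equivariantly to a representation of $\mathrm{GL}_D\times B$. By ergodicity, the image lies in one orbit. By (2.3), it lies in one $\mathrm{GL}_D$-orbit.

The preimage of a point is a subbundle $Y_r$ with algebraic structure group. We may choose the $Y_r$ nested, so they stabilize at some $Y$. Finite tensors are also constant on $gY$, so $gY=Yl$. Consequently, the translates of a tensor that is constant on $Y$ stay in a finite-dimensional space. ∎

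When $G$ acts on $E$, the pairs $(g,l)$ with $gY=Yl$ form an extension $\hat G$ of $G$ by $N$. It acts on frames by $y\mapsto gyl^{-1}$, preserving $Y$. We write $\hat\Gamma$ for the corresponding extension of $\Gamma$. In the frames of $Y$, the element $g$ acts on $E$ by the constant matrix $l$.

**Theorem 2.7.** *Let $E$ be a bundle, with $Y$ and $N$ as above.*

1. *If $E\to E'$ is an equivariant surjection of bundles, then $E^f\to E'^f$ is surjective.*
2. *$N$ is compact.*
3. *If $\tau$ is a finite-dimensional representation of $\hat\Gamma$, continuous on $N$, then every finite section of $Y\times_N\tau$ is constant as a map $Y\to\tau$.*

**Proof.**

*Step 1. If a bundle $W$ has an invariant Euclidean norm, then $1$ is not in the essential spectrum of $Q_1$ on $L^2(W)$.*

Otherwise there are $1+\operatorname{rank}W$ orthonormal sections $\xi_i$ that are as nearly invariant as we please. The functions $\langle\xi_i,\xi_j\rangle$ are then nearly invariant in $L^1$. The spectral gap gives an $L^1$ Poincaré inequality, by the coarea formula, so these functions are close to $\delta_{ij}$. Hence the $\xi_i$ are linearly independent in some fiber, which is impossible.

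*Step 2. For such $W$, every cocycle $\beta\colon\Gamma\to\mathcal T(W)$ is cohomologous to one with values in $W^f$.*

The cocycle defines an affine isometric action on $W$. For this action, let $z_p(x)\in W_x$ be the image under $\gamma_p^{-1}$ of the zero of $W_{\gamma_px}$. Apply Lem. 2.4, with $n=t$ and $\eta=1/10$, to the set $B_t$ where $|\beta(s)|>t^A$ for some generator $s$. Here $A$ is large.

Outside measure $e^{-ct}$, put $u_t(x)=z_p(x)$, where $p$ is the crossing of a good row and a good column of index at most $t$. Every $z_p$ on such a line is within $O(t^{A+2})$ of $u_t$. Good lines for $t$ and $t+1$ cross, so $|u_t-u_{t+1}|=O(t^{A+2})$.

For $s\in S_1$, choose a row $j$ that is good for both $x$ and $sx$, and compare the two grids at $(0,j)$. This gives $|s\cdot u_t(x)-u_t(sx)|=O(t^{A+2})$. For $s\in S_2$, use a column.

Let $t(x)$ be the level from which $x$ is never exceptional, and put $u(x)=u_{t(x)}(x)$. Since $t(x)$ has exponential tails, taking $u$ as the origin makes $\beta$ square integrable.

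The component of $\beta$ in the $\Gamma_1$-invariant sections is finite. On their orthogonal complement, the affine $\nu_1$-average is a strict contraction, by Step 1. Its unique fixed point is fixed by $\Gamma_2$. With this point as the origin, $\beta$ vanishes on $\Gamma_2$. Its values on $\Gamma_1$ are then $\Gamma_2$-invariant, hence finite.

*Step 3. If $W$ is irreducible, then its group $N$ is compact.*

The algebraic hull $L$ of $W$ [Z, §9.2] is irreducible, hence reductive. So $L$ is the stabilizer of the tensors it fixes, and we may assume $N\subset L$. Saturating $Y$ by the normalizer of $N$ in $L$ gives an invariant reduction. Hence $N$ is normal in $L$, and is reductive.

The Oseledets projections of the walk $(a_i)$ are $\Gamma_2$-invariant, hence finite. So they commute with the bundle $Y\times_N\mathfrak n\subset\operatorname{End}W$, which therefore has zero $\nu_1$-exponents. The same holds for $\nu_2$, and so for $\nu$.

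By the invariance principle [L], vanishing of the exponents gives an invariant field of probability measures on the projectivization of each irreducible summand. Thus $L$ fixes a measure on the projective space of each irreducible summand of $\mathfrak n$. By recurrence, the unipotent elements of $L$ fix its support pointwise. By irreducibility, they act trivially on $\mathfrak n$. Hence $[\mathfrak n,\mathfrak n]$ is compact.

Let $\mathfrak a$ be the $\mathbb R$-diagonalizable part of the center of $\mathfrak n$. The pairs $(x,W')$, with $W'$ a weight space of $\mathfrak a$ in $W_x$, form a finite extension $X'$ of $X$. Let $e(x,W')$ be the tensor square of a unit vector in the top exterior power of $W'$.

The logarithms of the factors by which $\Gamma$ rescales $e$ form a bounded cocycle with values in the functions on $X'$. These functions are the sections of a bundle over $X$ with an invariant norm. By Step 2, we may rescale $e$ so that the cocycle has finite values.

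The finite functions on $X'$ form a finite-dimensional algebra, so they are constant on the atoms of a finite invariant partition. For each atom, the fiberwise sum of $e$ over that atom is therefore a finite tensor, and $\mathfrak a$ kills it. Its summands are independent eigenvectors, so all weights vanish. Thus $\mathfrak a=0$, and $N$ is compact.

*Step 4. The conclusion of Step 2 holds for every irreducible $W$.*

Suppose every element of $\Gamma_1\cup\Gamma_2$ has zero exponents on $W$. By Step 3, the matrices $l$ then form an irreducible group whose eigenvalues all have modulus one. Such a group is bounded, by Burnside's argument. So $W$ has an invariant norm, and Step 2 applies.

Otherwise we may assume that some $a\in\Gamma_1$ has a positive exponent. Consider the $\Gamma_2$-invariant subbundles $U$ such that the affine action on $W/U$ has a $\Gamma_2$-fixed section.

The sum of the nonpositive Oseledets spaces of $a$ is a proper subbundle of this kind. Indeed, on the quotient a convergent series gives an $a$-fixed section, which is unique by recurrence.

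The $\Gamma_2$-socle of $W$ is $\Gamma_1$-invariant, so $W$ is semisimple under $\Gamma_2$. Hence the subbundles $U$ are closed under intersection. The smallest one is $\Gamma_1$-invariant, so it is zero. Thus we may assume that $\beta$ vanishes on $\Gamma_2$, and then its values are finite.

*Step 5. If $W$ is irreducible and $\mathcal E$ is a finite-dimensional representation of $\Gamma$, then*
$$H^1\bigl(\Gamma,\mathcal E^*\otimes(\mathcal T(W)/W^f)\bigr)=0.$$

By induction on length, we may assume $\mathcal E$ is irreducible. Then $X\times\mathcal E$ is irreducible, by (2.3). So $\mathcal E^*\otimes W$ has reductive hull and is semisimple. This reduces us to trivial $\mathcal E$.

If $W^f=0$, apply Step 4. Otherwise $W=X\times W^f$, and we are given a cocycle $\beta$ modulo constants. Then $\beta(\gamma)(x)-\beta(\gamma)(x')$ is a true cocycle over $X^2$. By Step 4, it is the coboundary of some $U(x,x')$, up to constants.

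The section $U(x,x')+U(x',x'')-U(x,x'')$ over $X^3$ is finite, hence constant. So $U(x,x')=u(x)-u(x')+\text{const}$, and $\beta$ is the coboundary of $u$ modulo constants.

*Step 6. Completion of the proof.*

For (1), we may assume by induction that the kernel $W$ is irreducible. Choose a linear lift of $\mathcal E=E'^f$ to $\mathcal T(E)$. By Step 5, we may adjust it so that its coboundary has values in $\mathcal E^*\otimes W^f$. Its image, together with $W^f$, then spans a finite-dimensional invariant space.

For (2), it suffices to find a finite Riemannian metric on $E$. Let $W\subset E$ be irreducible. It has a finite metric by Step 3, and $E/W$ has one by induction. By (1), there is a finite projection $E\to W$. Add the two pulled-back metrics.

For (3), embed $\tau|_N$ in a tensor space $T$. The space $\operatorname{Hom}_N(\tau,T)$ is a finite-dimensional representation of $\Gamma$. So composing a finite section with the embedding gives a finite tensor, which is constant on $Y$. ∎

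## 3. The differentiable category

**Theorem 3.1.** *Suppose*

- *$E$ is a smooth vector bundle over $M$, on which $\Gamma$ acts smoothly, and*
- *$s$ is a finite measurable section of $E$.*

*Then, for each $\eta>0$, some $C^\infty$ section agrees with $s$ outside a set of measure less than $\eta$.*

**Proof.** After tensoring with $(E^f)^*$, we may assume $s$ is invariant. Apply Thm. 2.7 to $TM\oplus E$. A frame $y\in Y$ over $x$ identifies $T_xM$ and $E_x$ with fixed representations $V$ and $W$ of $\hat\Gamma$.

Fix $k\ge3$. A *polynomial* has degree less than $k$, in normal coordinates and a radially parallel trivialization. We use the Remez inequality: a polynomial that is at most $\delta$ on a definite proportion of a ball is $O(\delta)$ on the whole ball.

Say that $s$ is *$(r,\delta,\eta)$-polynomial at $x$* if there is a polynomial $\phi_x$ such that

- its coefficients are at most $\delta r^{1/2-k}$, and
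- $|s-\phi_x|\le\delta$ on $B(x,r)$, outside relative measure $\eta$.

A fixed smooth change of coordinates takes $\phi_x$ to a polynomial plus an error $O(\delta r^{1/2})$ on this ball.

Fix a small $\eta_0>0$. Let $\omega(r)$ be the infimum of the $\delta$ for which $s$ is $(r,\delta,\eta_0)$-polynomial outside measure $\eta_0$. We will show that $\omega(r)=O(r^{k-1})$.

*Step 1. If $R=e^{Cn}r$ is small and $\delta>\omega(R)$, then $s$ is $(r,e^{C'n}\delta,Ce^{-cn})$-polynomial outside measure $Ce^{-cn}$.*

By Remez, the polynomials at scale $R$ of two points within $R/2$ differ by $O(\delta)$. By Fubini, there is thus a set $\Omega$ of measure greater than $0.999$ such that $|s(x')-\phi_x(x')|=O(\delta)$ whenever $x,x'\in\Omega$ are within $R/2$.

Let $\Omega_n=\{Q^n1_\Omega>0.99\}$. By (2.2), all $x$ outside measure $Ce^{-cn}$ lie in $\Omega_n$ and have $\Omega_n$ of relative measure at least $1-Ce^{-cn}$ in $B(x,r)$. Fix such an $x$.

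For $\gamma x\in\Omega$, let $\phi^\gamma$ be the Taylor polynomial of $\gamma^{-1}\phi_{\gamma x}$ at $x$. For each $x'\in\Omega_n\cap B(x,r)$, a set of $\gamma$ of $\nu^{*n}$-measure at least $0.98$ has $\gamma x,\gamma x'\in\Omega$. For these, $|s(x')-\phi^\gamma(x')|\le e^{C'n}\delta$.

Hence, with probability at least $0.9$, the polynomial $\phi^\gamma$ approximates $s$ on two thirds of the ball. Any two of these polynomials are close, by Remez, and each $x'$ is served by one of them. So any one of them will do.

*Step 2. Blowing up.*

Suppose $\omega(r)/r^{k-1}$ is unbounded. Choose $\varepsilon_j\to0$, with $\delta_j=\omega(\varepsilon_j)$, such that $\omega(R\varepsilon_j)\le2R^{k-1}\delta_j$ for each $R\ge1$ and all large $j$. By Step 1, for each $\eta$ there is $C_\eta$ such that, for each $R\ge1$ and all large $j$,

**(3.2)** $s$ is $(R\varepsilon_j,\ C_\eta R^{k-1}\delta_j,\ \eta)$-polynomial outside measure $\eta$.

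Put $F_j(y,v)=\delta_j^{-1}\,y^{-1}s(\exp_x\varepsilon_jyv)\in W$.

Consider pairs $(m,w)$, where $m$ is a measure on $V\times W$ projecting to Lebesgue measure on $V$, and $w\in W$. We use weak convergence over bounded subsets of $V$. A polynomial $\phi$ acts by adding $\phi$ to $m$ and $\phi(0)$ to $w$. This action is proper, and the quotient $\mathcal M$ is Polish. Let $\Theta_j(y)\in\mathcal M$ be the class of the graph of $F_j(y,\cdot)$ and the value $F_j(y,0)$.

Move $x$ to $\exp_x\varepsilon_jyv$, where $v$ has a fixed density. By Lusin's theorem, we can do this with a change of frame that tends to zero in probability, and a change in the law of $y$ that tends to zero in total variation. Together with (3.2), this makes the laws of $\Theta_j$ tight.

Let $\lambda$ be a limit law. In the rescaled coordinates, this move and each element of $\Gamma$ become affine in the limit. Hence:

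- **(a)** $\Theta_j$ is $N$-equivariant and asymptotically $\hat\Gamma$-equivariant, and $\lambda$ is $\hat\Gamma$-invariant.
- **(b)** Write $m=\int m_v\,dv$. If $v$ is chosen with any density and $w'$ with law $m_v$, then moving the marked point from $(0,w)$ to $(v,w')$ preserves $\lambda$.

We also have:

- **(c)** A factor $X_0$ of $(\mathcal M,\lambda)$ is trivial if $\hat\Gamma$ acts on it through a dense subgroup of an amenable locally compact group that acts continuously.

To prove (c), note from (a) that $\Gamma$ has a spectral gap on $(\mathcal M/N)^2$. For any nonzero unitary representation $\pi$ of an amenable group, $\pi\otimes\bar\pi$ has almost invariant vectors. So $X_0/N$ is trivial.

Thus $N$ is transitive on $X_0$. Each $N$-type has a finite $\hat\Gamma$-orbit, since it occurs in a tensor space. So $L^2(X_0)$ is a sum of finite-dimensional representations $\tau$ of $\hat\Gamma$.

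An equivariant map $\mathcal M\to\tau$ can be approximated by continuous $N$-equivariant maps, which pull back to nearly invariant sections of $Y\times_N\tau$. By Step 1 of Thm. 2.7, these are close to finite sections. By 2.7(3), those are constant. This proves (c).

*Step 3. Almost surely, $m$ is the graph of a function $F\colon V\to W$.*

By (b), the law of $m$ is translation invariant, $0$ is almost surely a Lebesgue point of $v\mapsto m_v$, and $w$ has conditional law $m_0$.

The probability measure $m_0-w$ on $W$ is an equivariant function on $\mathcal M$. Its mean is invariant, so $\hat\Gamma$ acts on the span of the support of that mean through a compact group. By (c), $m_0-w$ is almost surely constant. No probability measure is invariant under a nonzero translation, so $m_0$ is a point mass.

*Step 4. Almost surely, $F$ is a polynomial.*

Write $\Delta_vF=F(\cdot+v)-F$. Differences of order $l\ge k$ are well-defined stationary random functions, continuous in probability. By (3.2) and stationarity,

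**(3.3)** the variables $\Delta_{v_1}\cdots\Delta_{v_l}F(0)\big/(1+\max|v_i|)^{k-1}$ form a tight family.

Let $\xi=(g_n)$ be a $\nu$-random walk, lifted to $\hat\Gamma$. For a representation $U$, let $U^{<0}(\xi)$ and $U^{\le0}(\xi)$ be the vectors with negative and nonpositive exponent. Since $\nu$ is symmetric, the exponents are symmetric about zero, and $U^{<0}(\xi)\cap U^{\le0}(\xi')=0$ for independent walks.

Every vector with $g_nu\to0$ has negative exponent. Indeed, on the equivariant subspace of such vectors, the norm of $g_n$ stays below $1/2$ after a fixed time with positive probability, and the ergodic theorem gives exponential decay.

Let $Z=\Delta_{v_1}\cdots\Delta_{v_k}F(0)$. Then $g_nZ$ has the law of $\Delta_{g_nv_1}\cdots\Delta_{g_nv_k}F(0)$.

- If all $v_i\in V^{<0}(\xi)$, then $g_nZ\to0$ in probability. So $g_n\to0$ on the span of the support of $Z$, and $Z\in W^{<0}(\xi)$.
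- If all $v_i\in V^{\le0}(\xi')$, then $Z\in W^{\le0}(\xi')$, by (3.3).

For $U\subset V$, let $I(U)$ be the ideal of difference operators generated by the $\Delta_u$, $u\in U$. We have shown that
$$I\bigl(V^{<0}(\xi)\bigr)^k\,I\bigl(V^{\le0}(\xi')\bigr)^k\,F=0 .$$

Let $V'$ be the essential span of the $V^{<0}(\xi)$. It is invariant. By symmetry of the exponents, $V/V'$ has zero exponents, and the $V^{\le0}(\xi')$ span $V$. Using finitely many walks, we get $I(V')^aI(V)^aF=0$ for large $a$.

Let $j\ge0$ be least such that $I(V')^{j+1}I(V)^bF=0$ for some $b\ge k$. Consider
$$f=\Delta_{v_1}\cdots\Delta_{v_j}\Delta_{u_0}\cdots\Delta_{u_b}F(u),\qquad v_i\in V',\quad u_i,u\in V .$$
It is multilinear in the $v_i$, and depends on $u_i$ and $u$ only modulo $V'$. So $f$ is an equivariant random function on $(V/V')^{b+2}$, with values in $W'=\operatorname{Hom}(V'^{\otimes j},W)$.

By (3.3), its values lie in $W'^{\le0}(\xi)$ for almost every $\xi$. So they lie in an invariant subspace $W''$ with zero exponents.

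As in Step 3 of Thm. 2.7, a linear group with zero exponents has amenable Zariski closure. Apply this to $V/V'\oplus W''$. By (c), $f$ is deterministic, and by stationarity it does not depend on $u$. Thus $I(V')^jI(V)^{b+2}F=0$, which forces $j=0$.

So $F$ is a polynomial of some degree. Its $k$-th differences are stationary, hence independent of the base point, and they vanish by (3.3).

*Step 5. Completion of the proof.*

By Step 4, $s$ is within $o(\delta_j)$ of a polynomial on nearly all of nearly every $\varepsilon_j$-ball. Compare this polynomial with the one given by (3.2), for small $\eta$ and large $R$. Its coefficients are at most
$$C_\eta R^{-1/2}\delta_j\varepsilon_j^{1/2-k}+O_{R,\eta}(\delta_j\varepsilon_j^{1-k})<\tfrac12\delta_j\varepsilon_j^{1/2-k}.$$
So $\omega(\varepsilon_j)\le\delta_j/2$, a contradiction. Hence $\omega(r)=O(r^{k-1})$.

Apply Step 1 with $r=2^{-j}$ and $n$ a large multiple of $\log j$. For almost every $x$ and all large $j$, we get a polynomial within $j^C2^{-j(k-1)}$ of $s$ on nearly all of $B(x,2^{-j})$. By Remez, the coefficients of these polynomials converge up to order $k-2$. So $s$ is approximately differentiable to order $k-2$ almost everywhere.

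By the theorem of Liu and Tai [LT], such a function agrees with a $C^{k-2}$ function off a set of arbitrarily small measure. Do this for every $k$. The jets are compatible at density points, so Whitney's Extension Theorem gives a $C^\infty$ section. ∎

## 4. The geometric category

Thm. 1.4 is the case $K=1$ of the following result.

**Theorem 4.1.** *In the setting of Thm. 1.4, suppose*

- *$K$ is a compact Lie group,*
- *$P\to M$ is a smooth principal $K$-bundle, and*
- *the action of $G$ lifts to a weakly mixing action on $P$ by smooth bundle automorphisms.*

*Then there exist*

- *a Lie group $H$ with finitely many components, and a lattice $\Lambda$ in $H$,*
- *compact subgroups $N_0\lhd N$ of $H$, with $N/N_0\cong K$, and*
- *a $K$-equivariant measurable isomorphism $P\cong\Lambda\backslash H/N_0$,*

*such that $G$ acts by affine maps on $P$ and on $M\cong\Lambda\backslash H/N$.*

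**Proof.** Let $\mathcal F=\operatorname{Fr}(M)\times_MP$, a principal bundle with group $J=\mathrm{GL}_d(\mathbb R)\times K$. Apply Thm. 2.7 to the sum of $TM$ and the bundle associated to a faithful representation of $K$. Since $\mathcal F$ is defined by invariant tensors, we may assume $Y\subset\mathcal F$ and $N\subset J$.

We write $\mu$ also for the natural probability measure on $Y$. Give $\mathcal F$ a $J$-invariant metric. An element of $\hat\Gamma$ lying over a word of length $n$ has derivatives of order $k$ bounded by $e^{C_kn}$.

*Step 1. The Lie algebra.*

By 2.7(1), the sequence $0\to\operatorname{ad}\mathcal F\to T\mathcal F/J\to TM\to0$ has a finite splitting. This is a measurable connection on $\mathcal F$. The subbundle $Y$ is defined by a finite tensor.

By Thm. 3.1, over a compact set $\Omega$ with $\mu(\Omega)>0.9$, both $Y$ and the connection agree with smooth ones, defined near $\Omega$. Call the smooth subbundle $Y'$. At almost every point, the jets do not depend on the extension. So we may differentiate these objects almost everywhere, in a way that is natural under $G$.

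The covariant derivative of the tensor defining $Y$ is finite, so it is constant on $Y$. Therefore the soldering form and the connection form together map each $T_yY$ isomorphically onto one fixed subspace $\mathfrak h\subset\mathbb R^d\oplus\mathfrak j$, containing $\mathfrak n$. Call this coframe $\vartheta$, and extend it to a smooth $N$-equivariant coframe on $Y'$. Its volume is a constant multiple of $\mu$.

The connection differs from each of its translates by a finite tensor. Hence $\hat g^*\vartheta=\pi(\hat g)\vartheta$, for a representation $\pi$ of $\hat G$ on $\mathfrak h$. We omit $\pi$ from the notation.

The structure function of $\vartheta$ is an equivariant map $Y\to\operatorname{Hom}(\Lambda^2\mathfrak h,\mathfrak h)$, so it is constant, by 2.7(3). After shrinking $\Omega$, its derivatives vanish to all orders over $\Omega$. Thus $\mathfrak h$ is a Lie algebra, and $\hat G$ acts on it by automorphisms. Let $\tilde H$ be the corresponding simply connected group, and write $|h|=|\log h|$ for $h$ near $1$.

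*Step 2. Local models.*

Let $n(y)$ be the function of (2.2), for $\Omega$ and $\theta=2/3$. If $\gamma y$ lies over $\Omega$, call $\gamma^{-1}Y'$, with its coframe, a *model* at $y$. For almost every $y$, all models at $y$ agree there to infinite order. Any two points with $n\le n_0$ have a **common** model, given by a word of length at most $n_0$.

For small $h\in\tilde H$, let $y\star h\in\mathcal F$ be the time-one flow of $\vartheta^{-1}(\log h)$ from $y$, in the model given by a shortest word. This is $N$-equivariant.

From now on $t\to\infty$ and $\varepsilon=2^{-t}$. A quantity is *negligible* if it is $O(\varepsilon^m)$ for every $m$. We write $y\approx z$ if their distance is negligible.

A point is *good* if $n(y)\le A\log t$. Here $A$ is so large that the remaining set $B_t$ has measure at most $t^{-4}$. Models at good points have derivatives bounded by powers of $t$.

Passing to a common model and using Taylor's theorem, we obtain the following, for good $y$ and $|h|,|h'|\le\varepsilon^{1/2}$.

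**(4.2)** If $\hat g$ lies over a fixed element of $G$ and $\hat gy$ is good, then $\hat g(y\star h)\approx(\hat gy)\star(\hat gh)$.

**(4.3)** If $z$ is good and $z\approx y\star h$, then $z\star h'\approx y\star(hh')$.

**(4.4)** If the base point of $y\star h$ is at negligible distance from a good point $x'$, then $y\star h$ is at negligible distance from a point of $Y$ over $x'$.

These hold at almost every good point, but good points miss a set of measure up to $t^{-4}$. This is far too large to allow $1/\varepsilon$ successive moves. We use the grid to make the exceptional set negligible.

*Step 3. Moving in the direction of a weight.*

Fix a pair of walks that is typical for Lem. 2.4 and for the Oseledets Theorem. Let $\gamma_p$ now denote any lift to $\hat\Gamma$. The lifts of the two factors commute modulo the compact group $N$, so each factor preserves the Oseledets splitting of $\mathfrak h$ defined by the other. This gives $\mathfrak h=\bigoplus\mathfrak h_\chi$, indexed by linear forms $\chi$ on $\mathbb R^2$, with
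$$\|\gamma_p|_{\mathfrak h_\chi}\|\le e^{\chi(p)+o(|p|)},\qquad[\mathfrak h_\chi,\mathfrak h_{\chi'}]\subset\mathfrak h_{\chi+\chi'} .$$

For $u\in\mathbb R^2$ with $\|u\|_\infty=1$, put $\mathfrak p_u=\bigoplus_{\chi(u)\le0}\mathfrak h_\chi$. Let $\mathcal H$ be the group of sequences $h=(h_t)$ in $\tilde H$ with $|h_t|=O(\varepsilon)$. Let $\mathcal P_u$ be the subgroup of sequences in $\exp\mathfrak p_u$. Put
$$Z^h_p(y)=\gamma_p^{-1}\bigl((\gamma_py)\star(\gamma_ph)\bigr).$$
This does not depend on the lift.

A sequence $S=(S_t)$ of maps of $Y$ *follows* $h\in\mathcal P_u$ *along* $u$ if the following holds for all $q,\eta>0$ and all large $L$. For $y$ outside measure $O(\varepsilon^q)$, and for all but $\eta Lt$ of the points $p=\lfloor iu\rfloor$ with $0\le i\le Lt$,
$$\gamma_py\text{ and }\gamma_pSy\text{ are good,}\quad\text{and}\quad Sy\approx Z_p^h(y).$$

Let $h\in\mathcal H$ have $\log h\in\mathfrak h_\chi$. We construct a sequence $Z$ that follows $h$ along **every** $u$ with $\chi(u)\le0$. All estimates are uniform in $h$.

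After reflecting the axes, assume that both coefficients of $\chi$ are nonpositive. Let $n=L(t)t$, where $L(t)\to\infty$ slowly. By Lem. 2.4, each $y$ outside negligible measure has a good row and a good column that cross at a point $p_0\in[n,2n]^2$.

Suppose $|p|\le n$, $\chi(p)\le C$, and $p$ lies on a good line. We can go from $p$ to $p_0$ along two good lines, increasing the coordinates. Then $\chi$ does not increase, so the images of $h$ remain smaller than $\varepsilon^{1/2}$. By (4.2), each step changes $Z_p^h(y)$ by a negligible amount times $e^{Cn}$. If $L(t)$ grows slowly enough, it follows that
$$Z_p^h(y)\approx Z^h_{p_0}(y).$$
The points $\lfloor iu\rfloor$ lie in distinct rows or in distinct columns, so this applies to most of them.

Let $Z(y)$ be the point of $Y$ nearest to $Z_{p_0}^h(y)$ in the same fiber of $\mathcal F$. On the exceptional set, put $Z(y)=y$.

The map $Z_{p_0}^h$ is pieced together from at most $t^C$ conjugates of short flows of $Y'$. So the base point of $Z(y)$ has a distribution with density at most $t^C$. Lem. 2.4 therefore applies to that base point too. By (4.4), $Z(y)\approx Z_{p_0}^h(y)$ outside negligible measure. Thus $Z$ follows $h$.

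*Step 4. An estimate for nearby points.*

Let $\delta=\varepsilon^m$, with $m$ large. For $y,z\in Y$ within distance $\delta^{3/4}$, define $\operatorname{pos}(y,z)\in\mathfrak h$ by projecting $\exp_y^{-1}z$ orthogonally to $T_yY$ and applying $\vartheta$. For other pairs it is infinite.

Put $Y_*=\{n\le\sqrt m\,t\}$. Common models show that, on $Y_*$, the size of $\operatorname{pos}$ is comparable to the distance within a factor $\varepsilon^{-C\sqrt m}$. They also show that $\operatorname{pos}$ is additive up to $O(\delta^{3/2})$ on triples whose relative positions are $O(\delta)$.

Let $S$ follow $h$, and let $S$ be measure preserving or be a sequence $Z$ from Step 3. Given $q$, choose $L$ large, and then $m$ much larger. There is a set $A_q$, with complement of measure $O(\varepsilon^q)$, on which $n(y),n(Sy)\le Lt$, and such that for $y,z\in A_q$,

**(4.5)** $\operatorname{pos}(Sy,Sz)=\operatorname{Ad}(h^{-1})\operatorname{pos}(y,z)+O(\delta^{3/2})$, whenever either position is $O(\delta)$.

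Indeed, take $\eta=1/10$, so some $p$ serves for both $y$ and $z$. Denote images under $\gamma_p$ by primes. If $\operatorname{pos}(y,z)=O(\delta)$, then $z'\approx y'\star w$, where
$$\log w=\gamma_p\operatorname{pos}(y,z)+O(\varepsilon^{-CL}\delta^2).$$
By (4.3),
$$(Sz)'\approx y'\star(wh')\approx(Sy)'\star(h'^{-1}wh').$$
Apply $\gamma_p^{-1}$ to obtain (4.5). The other case is symmetric.

*Step 5. The maps of Step 3 may be taken to be measure-preserving automorphisms.*

Let $\kappa$ be a smooth, compactly supported, $N$-invariant probability density on $\mathfrak h$, and let $\kappa_\delta$ be its rescaling to size $\delta$.

Suppose $n(y)\le Lt$. Near $y$, each fiber of $Y_*$ is within $O(\delta^{3/2})$ of the fiber of the model at $y$. On that model, $\operatorname{pos}(y,\cdot)$ has Jacobian $1+O(\delta^{1/2})$. So, for $w=O(\delta)$ and $a\in\mathrm{GL}(\mathfrak h)$ near $1$,
$$\int_{Y_*}\kappa_\delta\bigl(w\pm a\operatorname{pos}(y,z)\bigr)\,d\mu(z)\le\bigl(1+O(\delta^{1/2})\bigr)\,|\det a|^{-1}.$$
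Equality holds, up to the same error, except for the contribution of the base points omitted from $Y_*$.

Consider the measure $\kappa_\delta(\operatorname{pos}(Zy,z))\,d\mu(y)\,d\mu(z)$ on $A_q\times Y_*$.

- Its first marginal is at most $(1+O(\delta^{1/2}))\mu$.
- Its mass is at least $1-O(\varepsilon^q)$. Indeed, the omitted base points contribute at most $\varepsilon^{-CL}\mu(Y\setminus Y_*)$, by the density bound in Step 3.
- Its second marginal is at most $(1+O(\delta^{1/2}))\,|\det\operatorname{Ad}h|\,\mu$. Indeed, for fixed $z$, choose $y_0$ where the integrand is nonzero. By (4.5), wherever the integrand is nonzero,
$$\operatorname{pos}(Zy,z)=\operatorname{pos}(Zy_0,z)-\operatorname{Ad}(h^{-1})\operatorname{pos}(y_0,y)+O(\delta^{3/2}).$$

Taking $h=\exp(\pm\varepsilon v)$, we see that $\operatorname{tr}\operatorname{ad}v=0$ for every weight vector $v$. So $\det\operatorname{Ad}h=1$.

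Our measure is therefore within $O(\varepsilon^q)$ of a coupling of $\mu$ with itself. Graphs of automorphisms are weakly dense among such couplings. Put
$$D(S,S')=\int\min\bigl(1,\operatorname{dist}(Sy,S'y)\bigr)\,d\mu,$$
and write $S\sim S'$ if this is negligible. Diagonalizing over $q$ gives automorphisms $S\sim Z$. They follow $h$ along the same directions.

*Step 6. The relations of $\tilde H$ hold up to negligible error.*

In this step and the next, products of maps are read from left to right. Sequences of automorphisms have the following properties.

- Two sequences that follow $h$ along $u$ are equivalent, since they can be compared at a common $p$.
- If $S$ and $S'$ follow $h$ and $h'$ along $u$, then $SS'$ follows $hh'$, by (4.3).
- Composition with such sequences respects $\sim$, by (4.5).

Every element of $\mathcal P_u$ is a product of a bounded number of exponentials of weight vectors. So we obtain homomorphisms $\Phi_u$ from $\mathcal P_u$ to a monoid of sequences modulo $\sim$. By Step 3, $\Phi_u$ and $\Phi_{u'}$ agree on $\mathcal P_u\cap\mathcal P_{u'}$.

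We have $\mathcal H=\mathcal P_u\mathcal P_{-u}$. So the formula
$$\Phi(hh')=\Phi_u(h)\Phi_{-u}(h'),\qquad h\in\mathcal P_u,\quad h'\in\mathcal P_{-u},$$
gives a well-defined map on $\mathcal H$.

If $u'$ is near $u$, then $\mathcal P_{\pm u'}\subset\mathcal P_{\pm u}$, so $u'$ gives the same map. The set of directions is connected, so $\Phi$ does not depend on $u$. Hence $\Phi(hh')=\Phi(h)\Phi(h')$ whenever $h$ lies in some $\mathcal P_u$. These subgroups generate $\mathcal H$, so $\Phi$ is a homomorphism.

*Step 7. $\tilde H$ acts on $Y$, and $\hat G$ normalizes the action.*

Represent $\Phi$ by maps $\Phi_t(h)$, using coordinates of the second kind for a basis of weight vectors. The relations of Step 6 hold for all sequences, so they hold uniformly for $|h|\le C\varepsilon$. By uniqueness of followers, we also have $\Phi_{t+1}(h)\sim\Phi_t(h)$.

Consider a word of length $O(1/\varepsilon)$ in these maps, and alter it at one place by a negligible error. By (4.5), each subsequent letter changes the size $e$ of the discrepancy in position to at most $(1+C\varepsilon)e+C\delta^{3/2}$, outside measure $O(\varepsilon^q)$. So the discrepancy stays below $\delta$, and the product changes by $O(\varepsilon^{q-1})$ in the metric $D$. Since $q$ is arbitrary, the change is negligible.

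Given a piecewise smooth path from $1$ to $h\in\tilde H$, divide it into $O(1/\varepsilon)$ increments of size $O(\varepsilon)$, and multiply the corresponding maps. Replacing $t$ by $t+1$, or the path by a homotopic one, requires $O(\varepsilon^{-2})$ alterations of the kind just considered.

The products therefore converge to a measure-preserving map $T(h)$ that depends only on $h$. Concatenation of paths shows that $T$ is a right action. For $h=O(\varepsilon)$, we have $T(h)\sim\Phi_t(h)$. In particular, $T$ is continuous.

The same estimate proves a uniqueness statement:

> If $R_s$ is a continuous flow of automorphisms, and $R_\varepsilon$ follows $\exp(\varepsilon v)$ along some $u$, then $R_s=T(\exp sv)$.

This applies to right multiplication by $\exp(sv)$, for $v\in\mathfrak n$.

Now let $\hat g$ lie over $G_1$, and let $v\in\mathfrak p_u$ with $u=(0,\pm1)$. Then $\hat g$ commutes, modulo $N$, with the elements $\gamma_p$ along $u$, and it preserves $\mathfrak p_u$. By (4.2), the $\hat g$-conjugate of $T(\exp\varepsilon v)$ follows $\exp(\varepsilon\hat gv)$. So $\hat g$ conjugates $T(\exp sv)$ to $T(\exp s\hat gv)$. These vectors $v$ span $\mathfrak h$. For $G_2$, use $u=(\pm1,0)$.

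*Step 8. Completion of the proof.*

Let $H$ be the group generated by $T(\tilde H)$ and $N$. It is a quotient of $\tilde H\rtimes N$, with identity component $T(\tilde H)$. Choose a Borel realization of its action [Z, App. B].

The row through the origin is good outside measure $O(t^{-2})$. So Step 3 and (4.3) give
$$\mu\{\,y:\operatorname{dist}(T(h)y,\ y\star h)>\varepsilon^2\,\}=O(t^{-2})\qquad\text{for }|h|\le\varepsilon .$$
By Fubini and Borel–Cantelli, almost every orbit map $h\mapsto T(h)y$ is approximately differentiable at $1$, with derivative $\vartheta_y^{-1}$. By Fubini again, it has an approximate derivative of this form at almost every $h$.

Injectivity of this derivative shows that the stabilizer $\Lambda$ is discrete. An almost everywhere approximately differentiable map agrees with a $C^1$ map on a set of positive measure [F, 3.1.8, 3.1.16]. Hence almost every $H$-orbit projects to a set of positive measure in $M$.

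These orbits are $N$-invariant, and $\Gamma$ permutes them. By weak mixing, one of them is conull. Thus $Y\cong\Lambda\backslash H$, and $\Lambda$ is a lattice. Since $\hat G$ normalizes $H$ and $N$, it acts by affine maps.

Finally, $N$ projects onto $K$. Otherwise $N$ would fix a nonzero vector in a nontrivial irreducible representation of $K$. This would give a nonconstant $G$-finite function on $P$, contrary to weak mixing.

Let $N_0$ be the kernel of this projection, so $P=Y/N_0$. Each $g$ has a lift $(g,l)$ with $l\in\mathrm{GL}_d(\mathbb R)$. This lift normalizes $N_0$ and induces $g$ on $P$. ∎

The next result contains Cors. 1.5 and 1.6.

**Corollary 4.6.** *Let $G$ and $M$ be as in Cor. 1.5. Let $K$ be compact and connected, and suppose the action lifts smoothly and ergodically to a principal $K$-bundle $P$. Then the conclusion of Thm. 4.1 holds, and*

1. *the actions on $P$ and $M$ are standard, and*
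2. *every simple factor of $K$ has dimension at most $d(d+1)/2$.*

**Proof.** After passing to a finite cover, write $G=G_1\times G_2$, where each $G_i$ contains a simple factor $G_i'$ with a spectral gap.

By [C, Mo], some tensor power of $L^2_0(M)$ is tempered for $G_i'$. A discrete nonabelian free subgroup of $G'_i$ then has a stable spectral gap, since otherwise all even tensor powers would have almost invariant vectors for it. Take this subgroup as $\Gamma_i$. Ergodic actions of $G$ are weakly mixing, so Thm. 4.1 applies.

(1) The action of $G$ on each space of finite tensors is measurable, hence continuous. So $\hat G$ is a Lie group. Because $G$ has no compact factors, a cover of $G$ lifts to $\hat G$ and centralizes $N$. It acts smoothly on $\mathcal F$ and preserves $Y$, so its vector fields are tangent to $Y$ almost everywhere.

Their $\vartheta$-components form an equivariant map $Y\to\operatorname{Hom}(\mathfrak g,\mathfrak h)$, which is constant by 2.7(3). So the flow of an element of $\mathfrak g_1$ agrees with $y\star\exp(sv)$ to infinite order, for some $v\in\mathfrak h$ fixed by $G_2$. This flow commutes with $G_2$, so it follows $\exp(\varepsilon v)$ along $(0,1)$. By Step 7, it lies in $H$. The same holds for $\mathfrak g_2$.

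(2) Passing to a quotient, we may assume that $K$ is simple and adjoint. Suppose $\dim K>d(d+1)/2$.

The projection $N\to\mathrm{GL}_d(\mathbb R)$ has a nontrivial kernel, which is normal in $K$. So $N=N_0\times K$. Since $K$ acts trivially on $\mathfrak h/\mathfrak k$, we have $H^\circ=H_1\times K$, where
$$\dim H_1=d+\dim N_0\le d(d+1)/2 .$$
The image of $G$ centralizes $K$, so it lies in $H_1$.

Each $G_i'$ is ergodic on $Y$. Indeed, a $G_i'$-invariant, $N$-equivariant map from $Y$ to a tensor space is a $\Gamma_i$-finite tensor, so it is constant.

Hence $H^\circ$ is transitive, and $\Lambda\cap H^\circ$ projects densely to $K$. Its intersection with $K$ is finite and normal in $K$, hence trivial. We thus have a lattice $\Lambda_1$ in $H_1$, and a homomorphism $\Lambda_1\to K$ with dense image.

Let $\bar H$ be the quotient of $H_1$ by its amenable radical. The image of $\Lambda_1$ in $\bar H$ is a lattice, by Auslander's theorem [R, Thm. 8.24] and Borel density. The kernel is amenable, so its image in $K$ is virtually solvable and normal in a dense subgroup. That image is therefore trivial.

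By ergodicity, each factor of $\bar H$ on which the lattice is irreducible contains nontrivial commuting images of $G_1'$ and $G_2'$. So it has real rank at least two. By Margulis superrigidity [Ma], $\mathfrak k_{\mathbb C}$ is isomorphic to a simple factor of $\bar{\mathfrak h}_{\mathbb C}$. Thus $\dim K\le\dim H_1$, a contradiction. ∎
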